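\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Jac}{\operatorname{Jac}}

\begin{document}

\title[Symplectic varieties from polynomials of K3 type]{Irreducible symplectic varieties from polynomials of K3 type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J42, 14D07, 14K30, 14E30}
\keywords{irreducible symplectic varieties, Lagrangian fibrations, intermediate Jacobians, Hodge modules}

\begin{abstract}
We give a general construction of projective symplectic varieties with a Lagrangian fibration. It starts from a semi-invariant polynomial of K3 type, in any number of variables and possibly very singular. If the polynomial is nondegenerate we obtain an irreducible symplectic variety, fibered over a weighted projective space which is read off from the Jacobian ring.
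\end{abstract}

\maketitle

\section{Introduction and main results}

We work over $\C$. A normal variety $X$ is \textit{symplectic} if its smooth locus carries a closed nondegenerate holomorphic $2$-form $\omega$ which extends to any resolution. A \textit{Lagrangian fibration} of $X$ is a surjective projective morphism onto a normal variety, with connected fibers, whose general fiber is Lagrangian.

\begin{defn}[\cite{GKP}]
A projective symplectic variety $(X,\omega)$ is \textit{irreducible symplectic} if the pull-back of $\omega$ generates the algebra of reflexive forms of every finite quasi-\'etale cover of $X$.
\end{defn}

By Theorem 1.5 of \cite{HP}, a projective klt variety with numerically trivial canonical class has a quasi-\'etale cover which is a product of an Abelian variety, of Calabi--Yau varieties and of irreducible symplectic varieties. Smooth examples of the last kind are rare. Engel and Marquand have recently announced that those with $b_{2}\geq 5$ all belong to the known deformation classes (\cite{EM}, see also \cite{FWZ}). The known singular examples come mostly from three sources:
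\begin{enumerate}
\item moduli spaces of sheaves, in particular the varieties $M_{v}$ and $K_{v}$ which Perego and Rapagnetta \cite{PR} attach to K3 and Abelian surfaces;
\item finite group actions on known examples, through quotients and fixed loci (see for instance \cite{Ca});
\item compactified families of intermediate Jacobians.
\end{enumerate}

The third source goes back to Donagi and Markman \cite{DM}, and further integrable systems of this kind were found by Iliev and Manivel \cite{IM} and by Markushevich \cite{Ma}. The difficulty is to compactify them. Laza, Sacc\`a and Voisin \cite{LSV} did so for the hyperplane sections of a cubic fourfold. Sacc\`a \cite{Sac} proved that it is enough to extend the system over the codimension one points of a compact base. Liu, Liu and Xu \cite{LLX} carried this out for the cubic fivefolds containing a cubic fourfold, and obtained a variety of dimension 42 with $b_{2}\geq 24$. In these examples one has to find the right base and to describe the singular members of the family over its divisors.

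In this paper we prove an existence theorem for a whole class of such systems. The proof does not examine any singular member, and even the general member is allowed to be singular.

\subsection{Notation and main results}

Give positive integral weights to the variables of $R:=\C[x_{1},\dots,x_{N},t]$. Let $G\subseteq GL_{N}\times GL_{1}$ be a reductive group which preserves the grading and contains the one-parameter subgroup defining it. A polynomial or a form $\alpha$ has \textit{character} $\chi$ if $g^{*}\alpha=\chi(g)\alpha$ for all $g\in G$, and $R_{\chi}$ is the space of polynomials of character $\chi$. This space is finite dimensional, and $R^{G}=\C$. We write $dx:=dx_{1}\wedge\dots\wedge dx_{N}$.

\begin{defn}\label{def:k3}
Let $f_{0}\in\C[x_{1},\dots,x_{N}]$ be nonconstant of character $\chi$. We say that $(G,f_{0})$ is \textit{of K3 type} if:
\begin{enumerate}
\item $dx$ has character $\chi^{r}$ for an integer $r\geq 1$;
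\item letting $p:=N+1-r$, the mixed Hodge structure
$$T:=H^{N}(\{f_{0}\neq 0\},\Q)^{G}(p-2)$$
has $h^{2,0}(T)\neq 0$.
\end{enumerate}
We let $T_{tr}$ be the smallest Hodge substructure of $\gr^{W}_{2}T$ containing the $(2,0)$-part.
\end{defn}

For example, the equation of a smooth quartic surface ($r=1$) or of a smooth cubic fourfold ($r=2$) is of K3 type for $G=\Gm$, whatever the weight of $t$. In both cases $T$ is the primitive cohomology, up to a Tate twist.

We now deform $f_{0}$ in all the ways which do not change it along $t=0$. Let $A:=R_{\chi}\cap tR$, and for $a\in A$ let
$$f_{a}:=f_{0}+a,\qquad U_{a}:=\{f_{a}\neq 0\}\subseteq\C^{N+1},\qquad U'_{a}:=U_{a}\cap\{t\neq 0\},$$
$$H_{a}:=H^{N+1}(U_{a},\Q)^{G}(p-1),\qquad H'_{a}:=H^{N+1}(U'_{a},\Q)^{G}(p-1).$$
Let $\overline{H}_{a}$ be the image of $H_{a}$ in $H'_{a}$, and put $V_{a}:=\gr^{W}_{1}\overline{H}_{a}$. These spaces form variations of mixed Hodge structure $H,H',\overline{H},V$ on a dense open subset $A^{0}\subseteq A$. We will see that $V_{a}$ is the first cohomology of an Abelian variety. In the two examples above, this Abelian variety is the intermediate Jacobian of the weighted hypersurface $f_{a}=0$, up to isogeny.

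A variation \textit{has no unitary part} if its complexification has no nonzero local subsystem with relatively compact monodromy. Our first result is the following.

\begin{thm}\label{thm:A}
Let $(G,f_{0})$ be of K3 type, and let $V'$ be a direct summand of $V$ of rank $2n>0$ with no unitary part. There are a projective $\Q$-factorial terminal symplectic variety $X$ of dimension $2n$, a Lagrangian fibration $X\to B$ and a dominant rational map $\varphi:A\dashrightarrow B$ such that:
\begin{enumerate}
\item $H^{1}(X_{\varphi(a)},\Q)\simeq V'_{a}$ for general $a\in A$;
\item $T_{tr}$ is a Hodge substructure of $H^{2}(X,\Q)$, and $b_{2}(X)\geq\dim T_{tr}+2$;
\item if $V'_{a}$ is simple for very general $a$, then $X$ is irreducible symplectic.
\end{enumerate}
\end{thm}

Under a condition on $(G,f_{0})$ alone we can say much more. Let $G^{0}$ be the identity component of $G$, and let $\mathfrak{u}$ be the Lie algebra of $G$-invariant vector fields $\sum_{i}th_{i}\partial/\partial x_{i}$ with $h_{i}\in R$.

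\begin{defn}\label{def:nd}
A pair $(G,f_{0})$ of K3 type is \textit{nondegenerate} if $G^{0}$ is a diagonal torus of dimension $N-2r-1$, and it has a character $\theta$ for which the following hold.
\begin{enumerate}
\item The $\theta$-unstable locus in $\C^{N+1}$ has codimension at least 2, and the stabilizers on its complement are finite. The quotient of this complement by $G^{0}$ is then a smooth proper toric Deligne--Mumford stack $Z$ of dimension $2r+2$.
\item The equation $f_{0}=0$ defines a smooth divisor $S$ in $Z_{0}:=\{t=0\}\subseteq Z$, and $H^{2r-1}(S,\Q)=0$.
\item Either $r=1$ or $\theta=\chi$.
\item If $\xi\in\mathfrak{u}$ and $\xi(f_{0})=0$, then $\xi=0$.
\end{enumerate}
\end{defn}

Let $\Jac(f_{0}):=\C[x]/(\partial f_{0}/\partial x_{i})$ be the Jacobian ring, and let
$$J:=A/\mathfrak{u}(f_{0})=\bigoplus_{j\geq 1}\big(t^{j}\Jac(f_{0})\big)_{\chi}.$$
We give weight $j$ to the $j$-th summand, and write $\PP(J)$ for the associated weighted projective space. The main result of the paper is the following.

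\begin{thm}\label{thm:B}
Let $(G,f_{0})$ be nondegenerate, with $\dim J=n+1\geq 2$. Then $V$ has rank $2n$, and there is a $\Q$-factorial terminal irreducible symplectic variety $X$ of dimension $2n$ with a Lagrangian fibration
$$X\longrightarrow\PP(J)$$
whose general fibers have first cohomology $V_{a}$. The fundamental group of $X_{reg}$ is finite and Abelian, and $b_{2}(X)\geq\dim T_{tr}+2$.
\end{thm}

The hypotheses are easy to check. We record two consequences.

\begin{cor}\label{cor:ex}
\begin{enumerate}
\item Let $f_{0}$ be a quasi-homogeneous polynomial of degree $d$ in $2r+2$ variables with an isolated singularity. Suppose that its weights satisfy $\sum w_{i}=rd$ and $w_{i}+w_{j}\leq d$ for $i\neq j$. For every $\tau\geq 1$, the space $\PP(\bigoplus_{j\geq 1}\Jac(f_{0})_{d-j\tau})$, if it has positive dimension, is the base of a Lagrangian fibration of an irreducible symplectic variety.
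\item For every $m\geq 0$ there is a singular $\Q$-factorial terminal irreducible symplectic variety of dimension $60m+224$, with $b_{2}\geq 22$ and with a Lagrangian fibration over
$$\PP(1^{m+21},2^{4m+22},3^{6m+22},4^{8m+22},5^{5m+13},6^{6m+13}).$$
For infinitely many $m$ it is not a locally trivial deformation of any $M_{v}$ or $K_{v}$.
\end{enumerate}
\end{cor}

Point (1) applies, for every $\tau$, to each of the 95 families of K3 surfaces in weighted projective $3$-spaces. Here are some cases, with $f_{0}$ very general.
$$\begin{array}{c|c|c|c|c}
(w_{i};d) & \tau & \dim X & \text{base} & b_{2}\geq\\ \hline
(1^{6};3) & 2 & 10 & \PP^{5} & 24\\
(1^{6};3) & 1 & 42 & \PP(1^{15},2^{6},3) & 24\\
(1^{4};4) & 1 & 60 & \PP(1^{16},2^{10},3^{4},4) & 23\\
(1,1,1,3;6) & 1 & 104 & \PP(1^{18},2^{15},3^{10},4^{6},5^{3},6) & 23\\
(1,6,14,21;42) & 1 & 480 & \text{weights }1,\dots,42 & 14
\end{array}$$
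Up to isogeny, the first two rows are the fibrations of \cite{LSV} and \cite{LLX}. Moduli spaces of sheaves occur as well (see Remark \ref{oss:mv}), so all three are instances of one construction.

\begin{oss}
The construction is modeled on the deformations of negative weight of a simple elliptic singularity \cite{Lo}. The proof combines two known facts. For a Lagrangian fibration of a manifold, the tangent sheaf of the base is the lowest Hodge piece of the intersection complex of the variation (see \cite{BS}). Moreover, the Hodge filtration of the complement of any hypersurface is contained in the filtration by the order of the pole \cite{DD}, \cite{Sa2}. In section 2 we prove a converse to the first fact, which relies on Sacc\`a's theorem. In section 3 we show that the second fact gives exactly the hypothesis of this converse. Section 4 contains the proof of Theorem \ref{thm:B}; as in \cite{PR}, irreducibility comes from the fundamental group of the smooth locus.
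\end{oss}

\begin{oss}
These results do not produce a new smooth example, or an example known to have $b_{2}>24$. We also do not determine which pairs $(G,f_{0})$ give deformation equivalent varieties.
\end{oss}

\section{Symplectic varieties from variations of Hodge structure}

In this section we give a criterion for a variation of Hodge structure to come from a Lagrangian fibration. The two conditions in the criterion are introduced in section 2.1. In section 2.2 we translate them into properties of a $2$-form, and the criterion is proved in section 2.3.

\subsection{Period forms}

Throughout this section, $V$ is a polarizable rational variation of Hodge structure of type $(1,0)+(0,1)$ and of rank $2n>0$ on a smooth variety $P^{0}$, and we suppose that it contains a lattice. It is then the first cohomology of an Abelian scheme over $P^{0}$. We let $\mathcal{F}:=F^{1}(V\otimes\OO)$. A \textit{period form} is a section $\sigma$ of $\Omega^{1}\otimes\mathcal{F}$ such that $\nabla\sigma=0$. We view it as a morphism from the tangent sheaf $\Theta$ to $\mathcal{F}$.

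Let $D$ be a prime divisor on a smooth birational model of $P^{0}$. Near a general point of $D$, let $\mathcal{E}$ be the sheaf of holomorphic sections of $\mathcal{F}$, defined outside $D$, whose Hodge norm is locally square integrable. We will use two standard descriptions of it.
\begin{enumerate}
\item[(E1)] $\mathcal{E}$ is the lowest Hodge piece $F^{1}IC(V)$ of the Hodge module $IC(V)$ (see \cite{Sa1}, \cite{BS}). If the monodromy around $D$ is unipotent, it is the piece $F^{1}$ of Deligne's canonical extension.
\item[(E2)] $\mathcal{E}^{\vee}$ is the Lie algebra of the N\'eron model along $D$.
\end{enumerate}
The second one is classical for unipotent monodromy. In general one makes the monodromy unipotent by a base change $z=u^{e}$, and chooses a basis $s_{i}$ of $\mu_{e}$-eigenvectors of $F^{1}$ of the canonical extension. By \cite{Ed} the Lie algebra is spanned by the invariant sections $u^{a_{i}}s_{i}^{\vee}$ with $0\leq a_{i}<e$, while $\mathcal{E}$ is spanned by the sections $u^{-a_{i}}s_{i}$.

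\begin{defn}
Let $\sigma$ be a period form.
\begin{enumerate}
\item $\sigma$ is \textit{regular} if, for every smooth divisor $D$ in a smooth variety $Y$ and every morphism $Y\setminus D\to P^{0}$ with unipotent monodromy around $D$, the pull-back of $\sigma$ is holomorphic on $Y$ with values in the canonical extension.
\item $\sigma$ is \textit{complete} along a prime divisor $D$ of a birational model of $P^{0}$ if $\mathcal{E}\subseteq\sigma(\Theta)$ at the general point of $D$.
\end{enumerate}
\end{defn}

Completeness only depends on the valuation defined by $D$. Recall that the restriction of a divisorial valuation to a subfield is either trivial or a multiple of a divisorial valuation.

\begin{lem}\label{lem:desc}
Suppose that $(V,\sigma)$ is the pull-back of $(V_{B},\sigma_{B})$ under a surjective morphism $\varphi:P^{0}\to B^{0}$ of smooth varieties.
\begin{enumerate}
\item If $\sigma$ is regular, so is $\sigma_{B}$.
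\item If $\sigma$ is complete along a divisorial valuation which is nontrivial on $\C(B^{0})$, then $\sigma_{B}$ is complete along its restriction.
\end{enumerate}
\end{lem}

\begin{proof}
A morphism to $B^{0}$ lifts rationally to $P^{0}$ after a finite cover of its source. For unipotent monodromy the canonical extension commutes with pull-back, and a form is holomorphic if it becomes so on a finite cover. This proves (1).

For (2) we choose models on which $\varphi$ maps the first divisor onto the second. At a general point it has the form $(u,y,y')\mapsto(z,y)=(u^{e},y)$. Let $s$ be a section of $\mathcal{E}$ on the target. Then $u^{e-1}s$ is square integrable on the source, so $u^{e-1}s=\sigma(\xi)$ for a holomorphic vector field $\xi$. Since $\sigma$ does not involve $y'$, we may fix $y'$ and take $\xi=\alpha\partial_{u}+\sum\beta_{i}\partial_{y_{i}}$. Averaging, we may suppose that $\mu_{e}$ acts on $\xi$ as on $u^{e-1}$. Then $\alpha$ and $\beta_{i}/u^{e-1}$ are holomorphic functions of $(z,y)$, and
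$$s=\sigma_{B}\Big(e\alpha\,\partial_{z}+\sum(\beta_{i}/u^{e-1})\partial_{y_{i}}\Big).\qedhere$$
\end{proof}

The next lemma removes the superfluous parameters.

\begin{lem}\label{lem:red}
Suppose that $\sigma$ is regular and generically surjective, and that $V$ has no unitary part. After shrinking $P^{0}$, the pair $(V,\sigma)$ is the pull-back of a pair $(V_{B},\sigma_{B})$ under a smooth surjective morphism $\varphi:P^{0}\to B^{0}$ with connected fibers, and $\sigma_{B}$ is an isomorphism.
\end{lem}

\begin{proof}
We may suppose that $\sigma$ is surjective. The period map is algebraic. We let $\varphi$ be its generic Stein factorization, and shrink so that $\varphi$ is a smooth topological fibration. We claim that $\ker\sigma=\ker d\varphi$.

If $\sigma(\xi)=0$, then $\nabla\sigma=0$ gives
\begin{equation}\label{eq:flat}
\nabla_{\xi}\sigma(\eta)=\sigma([\xi,\eta])
\end{equation}
for every vector field $\eta$. Hence $\nabla_{\xi}$ preserves $\mathcal{F}$, that is, $d\varphi(\xi)=0$.

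For the converse we add a level structure. This replaces $\varphi$ by a fibration $\varphi':P'\to B'$ with connected fibers, where $P'$ is \'etale over $P^{0}$ and $V$ comes from $B'$. After shrinking, $V'':=W_{1}R^{1}\varphi'_{*}\Q$ is a polarizable variation of weight one. By regularity, the restriction of $\sigma$ to the fiber over $b\in B'$ is a holomorphic $1$-form, with values in the fixed space $F^{1}V_{b}$, on a smooth compactification of that fiber. As $\sigma$ is closed, the classes of these forms define a morphism of local systems $V_{\C}^{\vee}\to V''_{\C}$. Its image lies in $F^{1}V''$, where the flat Hermitian form given by the polarization is definite. The image is therefore unitary.

By semisimplicity this image is a summand of $V_{\C}$. Having no unitary part is preserved by finite covers, because the vectors with bounded orbit are the same for a group and for a subgroup of finite index. Hence the morphism is zero. Holomorphic $1$-forms inject into cohomology, so $\sigma$ vanishes on the fibers, and the claim follows.

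If $\eta$ lifts a local vector field on $B^{0}$, then $\sigma(\eta)$ does not depend on the lift, and by (\ref{eq:flat}) it is flat along the fibers. These sections and their conjugates span $V_{\C}$. So $V$ is constant on the fibers, and $V$, $\mathcal{F}$ and $\sigma$ descend.
\end{proof}

\subsection{The symplectic form}

Suppose now that $\sigma$ is a period form on $B^{0}$ which is an isomorphism $\Theta\to\mathcal{F}$. Write the Abelian scheme as $\mathcal{A}=\mathcal{F}^{\vee}/\Lambda$, where $\Lambda$ is the dual of the lattice. The transpose of $\sigma$ identifies $\mathcal{F}^{\vee}$ with the cotangent bundle of $B^{0}$, and it sends the sections of $\Lambda$ to closed $1$-forms. As in \cite{DM}, the canonical symplectic form then descends to a symplectic form $\omega$ on $\mathcal{A}$. The fibers and the zero section are Lagrangian, and multiplication by $k$ pulls $\omega$ back to $k\omega$.

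\begin{lem}\label{lem:omega}
Suppose that $\sigma$ is regular, and let $M$ be a smooth projective compactification of $\mathcal{A}$.
\begin{enumerate}
\item The form $\omega$ is holomorphic on $M$.
\item If $\sigma$ is complete along $D$, then $\omega$ is nondegenerate on the identity component of the N\'eron model along $D$.
\item The class $[\sigma]\in H^{1}(B^{0},V_{\C})$ is nonzero. The smallest Hodge substructure of $H^{1}(B^{0},V)$ containing it is a direct summand of $H^{2}(M,\Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A prime divisor $E\subseteq M\setminus\mathcal{A}$ lies over a divisor of some model of $B^{0}$. We make a finite base change which is sufficiently ramified along this divisor. The monodromy becomes unipotent and, by Abhyankar's lemma, a divisor $E'$ above $E$ in the normalized pull-back has multiplicity one in its fiber. The total space is then smooth over the base at the general point of $E'$, so it maps there to the N\'eron model $\mathcal{N}$.

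It is thus enough to see that $\omega$ is holomorphic on $\mathcal{N}$. By regularity, the transpose of $\sigma$ is a holomorphic map from the Lie algebra $\mathcal{E}^{\vee}$ to the cotangent bundle of the base. Since the exponential is a local isomorphism onto the identity component, $\omega$ is holomorphic on that component. The other components are mapped into it by multiplication by some $k>0$, so $\omega$ is holomorphic on them too.

(2) By (1), $\omega$ is holomorphic on the N\'eron model. Along the zero section it is given by the pairing $\sigma$ between $\Theta$ and the Lie algebra, so (E2) gives $\sigma(\Theta)\subseteq\mathcal{E}$. By completeness we have equality. Hence the Lie algebra is identified with the cotangent bundle, and $\omega$ with its canonical form.

(3) The class of $\omega$ is zero on the fibers, and its image in the Leray quotient $H^{1}(B^{0},V_{\C})$ is $\pm[\sigma]$. If this image were zero, then $[\omega]$ would come from $B^{0}$, and restricting to the zero section would give $[\omega]=0$ on $\mathcal{A}$. This is impossible for a nonzero holomorphic form on $M$. Finally, the smallest Hodge substructure of $H^{2}(M,\Q)$ containing $[\omega]$ maps onto the one in the statement, and $H^{2}(M,\Q)$ is semisimple.
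\end{proof}

\subsection{The compactification criterion}

We use the following result. Its first part is due to Sacc\`a \cite{Sac}, and we quote both parts from Theorems 3.1 and 1.1 of \cite{LLX}.

\begin{thm}\label{thm:sac}
Let $(X_{0},\omega)$ be a smooth quasi-projective symplectic variety, with a morphism to a normal projective variety $B$ whose image has complement of codimension at least 2. Suppose that $\omega$ is holomorphic on a smooth compactification, and that the general fiber is a Lagrangian Abelian variety. Then $X_{0}$ is an open subset of a projective $\Q$-factorial terminal symplectic variety $X$, to which the morphism extends as a Lagrangian fibration $X\to B$. If the very general fiber is simple and the fibration is not isotrivial, $X$ can be taken irreducible symplectic.
\end{thm}

\begin{prop}\label{prop:crit}
Let $P$ be a normal projective variety, and $\sigma$ a regular period form on a smooth dense open subset $P^{0}$. Suppose that $\sigma$ is complete along every prime divisor of $P$, and that either $\dim P=n$ or $V$ has no unitary part.

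Then $V$ is the pull-back, under a dominant rational map $P\dashrightarrow B$, of the first cohomology of the fibers of a Lagrangian fibration $X\to B$, where $X$ is a projective $\Q$-factorial terminal symplectic variety. If $\dim P=n$ we may take $B=P$, and $X_{reg}$ contains the identity component of the N\'eron model over an open subset of $P_{reg}$ whose complement has codimension at least 2.
\end{prop}

\begin{proof}
Completeness implies that $\sigma$ is generically surjective. If $\dim P=n$, it is generically an isomorphism. We spread out the identity components of the N\'eron models along the divisors of $P$. By Lemma \ref{lem:omega} we get a variety $X_{0}$ to which Theorem \ref{thm:sac} applies.

In the other case we apply Lemmas \ref{lem:red} and \ref{lem:desc}, and obtain $\varphi:P^{0}\to B^{0}$ and $(\mathcal{A},\omega)$ over $B^{0}$. We have to find the right compactification of $B^{0}$, and we do so in three steps.

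\textit{Step 1: the zeros of $\omega^{n}$ come from the base.} Compactify $\mathcal{A}\to B^{0}$ to a morphism of smooth projective varieties. It is a good minimal model over $B^{0}$, so by Theorem 1.1 of \cite{HX} it has a relative good minimal model $X'$, which is terminal and contains $\mathcal{A}$. Let $g:X'\to B'$ be the relative ample model, so that $B'$ is birational to $B^{0}$.

By Lemma \ref{lem:omega}, the canonical divisor $\operatorname{div}(\omega^{n})$ of $X'$ is effective. It is vertical and $\Q$-linearly trivial over $B'$. Hence it equals $g^{*}L$ for an effective $\Q$-Cartier divisor $L$. By Theorem 0.2 of \cite{Am} there is a klt pair $(B',\Delta)$ with $K_{B'}+\Delta\sim_{\Q}L$.

\textit{Step 2: $L$ has numerical dimension zero.} Let $\widetilde{P}\to P$ be a resolution on which $\varphi$ gives a morphism $\widetilde{\varphi}:\widetilde{P}\to B'$. We claim that $\widetilde{\varphi}^{*}L$ is exceptional over $P$.

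Let $D$ be a prime divisor of $P$. If it dominates $B'$, it is not a component of $\widetilde{\varphi}^{*}L$. Otherwise it induces a divisorial valuation $w$ of $\C(B')$, along which $\sigma_{B}$ is complete by Lemma \ref{lem:desc}. Let $E$ be the special fiber of the identity component of the N\'eron model along $w$. By Lemma \ref{lem:omega}, and because $X'$ is terminal,
$$0=\operatorname{ord}_{E}(\omega^{n})\geq\operatorname{ord}_{E}(g^{*}L)=w(L).$$
So again $D$ is not a component of $\widetilde{\varphi}^{*}L$, which proves the claim. It follows that $h^{0}(B',kL+C)$ is bounded as $k$ grows, for every fixed Cartier divisor $C$.

\textit{Step 3: conclusion.} A klt pair of numerical dimension zero has a minimal model, on which the log canonical divisor is numerically trivial (\cite{Dr}, \cite{Go}). We thus get a birational map $B'\dashrightarrow B$ which contracts $L$, and whose inverse contracts no divisor. So an open subset $B^{*}\subseteq B$, with complement of codimension at least 2, is isomorphic to an open subset of $B'\setminus\operatorname{Supp}L$. The form $\omega$ is symplectic on the smooth locus $X_{0}$ of $g^{-1}(B^{*})$. As $X'$ is normal, the image of $X_{0}$ contains the general point of each divisor of $B$. We conclude by Theorem \ref{thm:sac}.
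\end{proof}

\section{Deformations of a polynomial of K3 type}

In this section $(G,f_{0})$ is of K3 type, and we prove Theorem \ref{thm:A}. The period form will be the derivative with respect to $a$ of the $G$-invariant form
$$\Omega_{a}:=\frac{dx\wedge dt}{t\,f_{a}^{r}},$$
whose residue along $t=0$ is, up to sign, $\Omega_{0}':=dx/f_{0}^{r}$. Section 3.1 describes the top of the Hodge filtration. In section 3.2 we deduce regularity and completeness, and section 3.3 concludes.

\subsection{The Hodge filtration and the order of the pole}

For a nonzero function $h$ on a smooth variety, the sheaf $\OO(*h)$ of functions with poles along $h=0$ underlies a mixed Hodge module. Its Hodge filtration satisfies
\begin{equation}\label{eq:pole}
F_{k}\OO(*h)\subseteq h^{-k-1}\OO,
\end{equation}
whatever the singularities of $h$ (see \cite{Sa2}, \cite{MP}), and it is zero for $k<0$. We will often use that morphisms of mixed Hodge modules are strict \cite{Sa1}.

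Let $\C^{m}$ be graded with positive weights, let $\Sigma$ be an affine space or a point, and let $\pi:\C^{m}\times\Sigma\to\Sigma$ be the projection. Let $h$ be a polynomial on $\C^{m}\times\Sigma$ which is homogeneous along $\C^{m}$. The sections of $\mathcal{H}:=\mathcal{H}^{0}\pi_{+}\OO(*h)$ are the relative $m$-forms with poles along $h=0$, modulo exact forms. This mixed Hodge module is generically the variation $H^{m}(\{h\neq 0\})$, and we index its Hodge filtration $F^{q}\mathcal{H}$ accordingly.

\begin{lem}\label{lem:hodge}
The sections of $F^{q}\mathcal{H}$ are the classes of the forms $u\cdot vol$, where $vol$ is the standard volume form of $\C^{m}$ and $u$ is a global section of $F_{m-q}\OO(*h)$.
\end{lem}

\begin{proof}
Let $\mathcal{M}:=\OO(*h)$, and let $i$ be the zero section of $\pi$. As $\mathcal{M}$ is equivariant for a contracting action of $\Gm$, the natural map $\pi_{+}\mathcal{M}\to i^{*}\mathcal{M}$ is an isomorphism \cite{Sp}. Hence the surjection of mixed Hodge modules $\mathcal{M}\to\mathcal{Q}:=i_{*}\mathcal{H}^{0}i^{*}\mathcal{M}$ induces an isomorphism $\mathcal{H}\simeq\mathcal{H}^{0}\pi_{+}\mathcal{Q}$.

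The map $\pi$ is finite on the support of $\mathcal{Q}$, so the Hodge filtration of $\mathcal{H}^{0}\pi_{+}\mathcal{Q}$ is computed by the filtered relative de Rham complex. Thus $F^{q}\mathcal{H}$ is the image of the sections of $F_{m-q}\mathcal{Q}\cdot vol$. By strictness, and because we are on an affine variety, these are the images of the sections of $F_{m-q}\mathcal{M}\cdot vol$.
\end{proof}

When $h$ is a semi-invariant of $G$, we may average over $G$. The invariant classes are then represented by invariant forms of the same kind. From now on $\mathcal{H}$ denotes the module attached to $\Sigma=A$ and to the universal polynomial $f=f_{0}+a$, so that $\mathcal{H}^{G}(p-1)$ extends $H$.

\begin{lem}\label{lem:top}
\begin{enumerate}
\item $F^{2}T$ is spanned by the class of $\Omega'_{0}$, and $T$ has weights at most 2.
\item $F^{p+1}\mathcal{H}^{G}=0$, and $F^{p}\mathcal{H}^{G}$ is contained in the $\OO_{A}$-module spanned by the classes of the forms $g\Omega_{a}/f_{a}$, with $g\in A$.
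\item For every $a\in A$ we have $t^{-1}f_{a}^{-r}\in F_{r-1}\OO(*tf_{a})$. In particular $[\Omega_{a}]\in F^{2}H'_{a}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem:hodge} and (\ref{eq:pole}), a class in $F^{2}T$ is represented by an invariant form $h\,dx/f_{0}^{r}$ with $h/f_{0}^{r}\in F_{r-1}$. Then $h$ is invariant, hence constant. Since $h^{2,0}(T)\neq 0$, the space $F^{2}T$ is the line spanned by $[\Omega'_{0}]$, and
\begin{equation}\label{eq:f0}
f_{0}^{-r}\in F_{r-1}\OO(*f_{0}).
\end{equation}
By Hodge symmetry, every type $(i,j)$ of $T$ other than $(2,0)$ and $(0,2)$ has $i,j\leq 1$.

(2) Classes in $F^{p+1}\mathcal{H}^{G}$ and in $F^{p}\mathcal{H}^{G}$ are represented by invariant forms $h\,dx\wedge dt/f^{k}$, with $k=r$ and $k=r+1$ respectively. Invariance means that $th$ has character $\chi^{k-r}$. For $k=r$ this forces $h=0$, because $R^{G}=\C$. For $k=r+1$ it says that $th\in A\otimes\OO_{A}$.

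(3) Let $\iota$ be the inclusion of the hyperplane $t=0$. We have an exact sequence of mixed Hodge modules
$$0\longrightarrow\OO(*f_{a})\longrightarrow\OO(*tf_{a})\longrightarrow\iota_{+}\OO(*f_{0})(-1)\longrightarrow 0.$$
The image of $t^{-1}u$, for $u\in\OO(*f_{a})$, lies in $F_{k}$ of the last term exactly when $u|_{t=0}\in F_{k}\OO(*f_{0})$. By (\ref{eq:f0}) and strictness, there is a global section of $F_{r-1}\OO(*tf_{a})$ which is congruent to $t^{-1}f_{a}^{-r}$ modulo $\OO(*f_{a})$. It has a simple pole along $t=0$, so by (\ref{eq:pole}) it equals $ht^{-1}f_{a}^{-r}$ for a polynomial $h\equiv 1$ modulo $t$. Averaging $h\Omega_{a}$ over $G$ we may suppose that $h$ is invariant, and then $h=1$. The last assertion follows from Lemma \ref{lem:hodge}.
\end{proof}

\subsection{The period form}

Since $U_{a}$ is affine, the residue along $t=0$ gives an exact sequence of admissible variations on $A^{0}$
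\begin{equation}\label{eq:res}
0\longrightarrow\overline{H}\longrightarrow H'\longrightarrow T\longrightarrow 0,
\end{equation}
in which $T$ is constant. The classes $[\Omega_{a}]$ form a section $\Omega$ of $F^{2}H'$ with constant residue. By Griffiths transversality, $\nabla\Omega$ is a closed $1$-form with values in $F^{1}\overline{H}$. In the direction $g\in A$ it is given by
\begin{equation}\label{eq:der}
\nabla_{g}\Omega=-r\,[g\Omega_{a}/f_{a}].
\end{equation}
By Lemma \ref{lem:top}(2) we have $F^{2}\overline{H}=0$, and the values of $\nabla\Omega$ span $F^{1}\overline{H}$. In particular $V$ has type $(1,0)+(0,1)$.

\begin{lem}
The variation $\overline{H}$ has weights at most 1, so that $V$ is a quotient of it.
\end{lem}

\begin{proof}
As $F^{2}\overline{H}=0$, the weights are at most 2 and $\gr^{W}_{2}\overline{H}$ has type $(1,1)$. By semisimplicity $\gr^{W}_{2}H'\simeq\gr^{W}_{2}\overline{H}\oplus\gr^{W}_{2}T$. The image of $\Omega$ lies in $F^{2}$, hence in the second summand, and so it is flat. Therefore $\nabla\Omega$ has image zero in $\gr^{W}_{2}\overline{H}$. Since its values span this space, the space is zero.
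\end{proof}

Let $V'$ be a nonzero direct summand of $V$. We let $\sigma$ be the image of $\nabla\Omega$ under $\overline{H}\to V'$, which is a period form. Pushing out (\ref{eq:res}) we get an extension
\begin{equation}\label{eq:ext}
0\longrightarrow V'\longrightarrow H''\longrightarrow T\longrightarrow 0,
\end{equation}
in which $\sigma=\nabla\Omega$.

\begin{prop}\label{prop:main}
The period form $\sigma$ is regular, and it is complete along every prime divisor of $A$.
\end{prop}

\begin{proof}
Let $Y\setminus D\to A^{0}$ be as in the definition of regularity. The pull-back of $H''$ is admissible and has unipotent monodromy, whose logarithm we call $\nu$. Its Hodge filtration extends by subbundles to the canonical extension, compatibly with the weight filtration \cite{SZ}. Since $\gr^{W}_{2}H''=\gr^{W}_{2}T$, the extension of $F^{2}H''$ maps isomorphically to $F^{2}T\otimes\OO_{Y}$. So $\Omega$ is holomorphic, and $\sigma$ has at most a logarithmic pole, with residue proportional to $\nu(\Omega)$.

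The limit mixed Hodge structure of $H''$ has weights at most 2, because this holds for $T$ and for the limit of $V'$. Thus $\nu(\Omega)$ lies in $F^{1}\cap W_{0}$ of the limit of $V'$. This intersection is zero, as $W_{0}$ has type $(0,0)$. Hence $\sigma$ is regular.

Now let $j:A^{0}\to A$ be the inclusion. The surjection $H\to V'$ extends to a morphism of mixed Hodge modules $\mathcal{H}^{G}(p-1)\to\mathcal{H}^{0}j_{*}V'$. Its image $\mathcal{I}$ restricts to $V'$ on $A^{0}$, so it contains $IC(V')$. By strictness, Lemma \ref{lem:top}(2) and (\ref{eq:der}), we have
$$F^{1}IC(V')\subseteq F^{1}\mathcal{I}\subseteq\sigma(\Theta_{A})$$
on the whole of $A$. By (E1) this is completeness.
\end{proof}

\subsection{The proof of Theorem \ref{thm:A}}\label{sec:pfA}

The substitutions $t\mapsto\lambda t$ commute with $G$ and define an action of $\Gm$ on $A$ with positive weights. They preserve $dx\wedge dt/t$. So we may take $A^{0}$ invariant, the variation $H''$ is equivariant, and $\Omega$ is invariant. As $\Gm$ is connected, it acts on $H''$ by parallel transport, and so $\sigma$ vanishes on the orbits. The finite kernel of the action on $A$ fixes the values of $\sigma$. These span $F^{1}V'$, so the kernel acts trivially on $V'$.

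It follows that $(V',\sigma)$ descends to a dense open subset of the weighted projective space $P:=(A\setminus\{0\})/\Gm$. Every prime divisor of $P$ is dominated by a divisor of $A$. By Proposition \ref{prop:main} and Lemma \ref{lem:desc}, the descended form is regular and is complete along every prime divisor of $P$. Proposition \ref{prop:crit} now gives $X$, $B$ and $\varphi$, and point (1). The fibration is not isotrivial since $V'$ has no unitary part, so point (3) follows from Theorem \ref{thm:sac}.

We are left with (2). The connecting map $T\to H^{1}(A^{0},V')$ of (\ref{eq:ext}) is a morphism of mixed Hodge structures which sends $[\Omega'_{0}]$ to a nonzero multiple of $[\sigma]$. Its target has weights at least 2, so it factors through $\gr^{W}_{2}T$. After shrinking, $H^{1}(B^{0},V')$ injects into $H^{1}(A^{0},V')$, so $[\sigma]\neq 0$ by Lemma \ref{lem:omega}(3). The Hodge structure $T_{tr}$ is simple, because $h^{2,0}(T)=1$. It therefore maps isomorphically onto the smallest Hodge substructure containing $[\sigma]$.

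By Lemma \ref{lem:omega}(3), $T_{tr}$ is contained in the transcendental part of $H^{2}$ of a resolution of $X$. As $X$ has rational singularities, this part lies in $H^{2}(X,\Q)$ (see Lemma 2.1 of \cite{BL}). An ample class of $X$ and the pull-back of an ample class of $B$ are independent modulo $T_{tr}$, which gives the bound on $b_{2}(X)$.\qed

\section{Nondegenerate polynomials give irreducible symplectic varieties}

We now suppose that $(G,f_{0})$ is nondegenerate, and we take $V'=V$. In section 4.1 we compute the kernel of $\sigma$, which identifies the base of the fibration. In section 4.2 we study the fundamental group of the smooth locus. Theorem \ref{thm:B} and Corollary \ref{cor:ex} are proved in sections 4.3 and 4.4.

\subsection{The base of the fibration}

The elements of $\mathfrak{u}$ preserve the grading of $R$ and raise the order in $t$. Hence $\mathfrak{u}$ is the Lie algebra of a unipotent group $\exp(\mathfrak{u})$ of automorphisms of $\C^{N+1}$. This group commutes with $G$ and acts on $f_{0}+A$. It preserves $t$, and also $dx\wedge dt$, because the divergence of $\xi\in\mathfrak{u}$ lies in $tR\cap R^{G}=0$. We identify $J$ with a complement of $\mathfrak{u}(f_{0})$ in $A$ which is graded by the degree in $t$.

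\begin{lem}\label{lem:slice}
The map $\mathfrak{u}\times J\to f_{0}+A$ sending $(\xi,b)$ to $\exp(\xi)(f_{0}+b)$ is an isomorphism.
\end{lem}

\begin{proof}
It is a $\Gm$-equivariant map between affine spaces with positive weights. Its differential at the origin is $(\xi,b)\mapsto\xi(f_{0})+b$, which is bijective by Definition \ref{def:nd}(4). The graded Nakayama lemma shows that the map on coordinate rings is surjective, and the two spaces have the same dimension.
\end{proof}

\begin{lem}\label{lem:ker}
Let $a\in A^{0}$ and $g\in A$. If $\sigma(g)=0$ at $a$, then $g=\xi(f_{a})$ for some $\xi\in\mathfrak{u}\oplus\C\,t\partial_{t}$.
\end{lem}

\begin{proof}
Let $Y\subseteq Z$ be the divisor $f_{a}=0$, which may be singular. Contracting $g\Omega_{a}/f_{a}$ with a basis of the Lie algebra of $G^{0}$, we get a form $\gamma$ of top degree on $Z\setminus Y$.

\textit{Step 1: the form $\gamma$ is exact.} Restriction to the $\theta$-stable locus, followed by integration along the orbits of the compact torus, gives morphisms of mixed Hodge structures
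$$H_{a}\to H_{Z}:=H^{2r+2}(Z\setminus Y)(r+1),\qquad H'_{a}\to H'_{Z}:=H^{2r+2}(Z\setminus(Y\cup Z_{0}))(r+1).$$
They send the class of $g\Omega_{a}/f_{a}$ to a nonzero multiple of $[\gamma]$.

We first check that $[\gamma]\in F^{1}H_{Z}$. The proof of Lemma \ref{lem:top}(3) applies without change to the universal polynomial $f$. Differentiating $t^{-1}f^{-r}$ in the direction $g$ and using strictness, we get $g/(tf^{r+1})\in F_{r}\OO(*f)$. We may suppose that $A^{0}$ is so small that the Hodge filtration restricts to the Hodge filtration over each of its points. Then $\gamma$ is a section of $\Omega_{Z}^{2r+2}\otimes F_{r}\OO(*Y)$, and $[\gamma]\in F^{1}H_{Z}$ by Lemma \ref{lem:hodge}.

The hypothesis says that the class of $g\Omega_{a}/f_{a}$ lies in $F^{1}\cap W_{0}$ of $\overline{H}_{a}$. The space $W_{0}H'_{Z}$ comes from the cohomology of the toric stack $Z$, so it has type $(0,0)$. Hence $[\gamma]$ is zero in $H'_{Z}$, and in $H_{Z}$ it belongs to the Gysin image of $H^{2r}(Z_{0}\setminus S)(r)$. As $H^{2r-1}(S)=0$, this group is a quotient of $H^{2r}(Z_{0})(r)$, which again has type $(0,0)$. Therefore $[\gamma]=0$ in $H_{Z}$.

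\textit{Step 2: $\gamma$ has a primitive with a pole of order at most $r$.} The space $F^{r+2}H^{2r+2}(Z\setminus Y,\C)$ is the hypercohomology in degree $2r+2$ of the complex
$$\Omega_{Z}^{r+2}\otimes F_{0}\OO(*Y)\longrightarrow\cdots\longrightarrow\Omega_{Z}^{2r+2}\otimes F_{r}\OO(*Y).$$
This description (see \cite{Sa1}, \cite{MP}) is valid on the stack $Z$. Indeed, the comparison with logarithmic forms on a resolution is local for the \'etale topology, and logarithmic Hodge theory holds on orbifolds \cite{St1}.

By Lemma \ref{lem:top}(3) and strictness, $f_{a}^{-r}\in F_{r-1}\OO(*f_{a})$. So $Y$ is reduced and its Hodge ideal $I_{r-1}$ is trivial. The Hodge ideals form a decreasing sequence \cite{MP}, hence $F_{k}\OO(*Y)=\OO((k+1)Y)$ for $0\leq k\leq r-1$. Moreover
$$H^{j}\big(Z,\Omega_{Z}^{2r+1-j}((r-j)Y)\big)=0\qquad\text{for }1\leq j\leq r-1.$$
This is vacuous if $r=1$. If $\theta=\chi$ then $Y$ is ample, and it is Bott vanishing (see \cite{BC}, \cite{Fu}). By Step 1 and the hypercohomology spectral sequence, $\gamma=d\beta$ for some $\beta\in H^{0}(Z,\Omega_{Z}^{2r+1}(rY))$.

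\textit{Step 3: conclusion.} The form $\Omega_{a}$ trivializes $K_{Z}+Z_{0}+rY$. So $\beta$ is obtained by contracting it with a section of $\Theta_{Z}(-Z_{0})$. Since $H^{1}(Z,\OO(-Z_{0}))=0$, the Euler sequence lifts this section to a $G^{0}$-invariant vector field $\xi$ on the stable locus which is divisible by $t$. It is polynomial, because the unstable locus has codimension at least 2.

The function $\xi(t)/t$ is invariant, hence constant. The divergence of $\xi$ with respect to $dx\wedge dt/t$ is invariant and divisible by $t$, hence zero. The Lie derivative of $\Omega_{a}$ along $\xi$ is then $-r\xi(f_{a})\Omega_{a}/f_{a}$. After rescaling $\xi$, the equation $\gamma=d\beta$ thus reads $g=\xi(f_{a})$. Averaging $\xi$ over $G$ finishes the proof.
\end{proof}

\subsection{The fundamental group}

\begin{prop}\label{prop:irr}
In Proposition \ref{prop:crit}, suppose that $P$ is a weighted projective space of dimension $n$. Then $\pi_{1}(X_{reg})$ is finite and Abelian, and $X$ is irreducible symplectic.
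\end{prop}

\begin{proof}
Let $\mathcal{A}\to P^{0}$ be the Abelian scheme, and $\Lambda$ the fundamental group of a fiber. The group $\pi_{1}(\mathcal{A})=\Lambda\rtimes\pi_{1}(P^{0})$ surjects onto $\pi_{1}(X_{reg})$. The zero section extends, inside $X_{reg}$, over an open subset of $P_{reg}$ whose complement has codimension at least 2. Such an open subset of a weighted projective space is simply connected. Hence $\pi_{1}(P^{0})$ maps trivially, and $\pi_{1}(X_{reg})$ is a quotient of the group of coinvariants of $\Lambda$.

If this group were infinite, $V$ would have a nonzero constant summand. The corresponding component of $\sigma$ would be nonzero, and by regularity it would give a holomorphic $1$-form on a resolution of the rational variety $P$. So the group is finite.

Let $\widetilde{X}\to X$ be the finite quasi-\'etale cover whose smooth locus is simply connected. The morphism $\widetilde{X}\to P$ has connected fibers, since $\Lambda$ surjects onto the Galois group. By Theorem 1.5 of \cite{HP}, $\widetilde{X}$ is itself a product. It has no Abelian factor as it is simply connected, and no Calabi--Yau factor of dimension at least 3 as it is symplectic. So $\widetilde{X}=\prod X_{i}$ with $X_{i}$ irreducible symplectic.

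Since $H^{1}(X_{i},\OO)=0$, the pull-back of an ample line bundle of $P$ is an exterior product of semiample line bundles. Thus $\widetilde{X}\to P$ is a product of fibrations $X_{i}\to B_{i}$. No $B_{i}$ is a point, because the general fiber is an Abelian variety. As $P$ has Picard number one, there is only one factor. So $\widetilde{X}$ is irreducible symplectic. It dominates every quasi-\'etale cover of $X$, and therefore $X$ is irreducible symplectic as well.
\end{proof}

\subsection{The proof of Theorem \ref{thm:B}}

The variation $H''$ is equivariant for the connected group $\exp(\mathfrak{u})$, and $\Omega$ is invariant. By Lemma \ref{lem:slice}, $(V,\sigma)$ is then the pull-back of its restriction to $J$ under the projection $A\simeq\mathfrak{u}\times J\to J$. As in section \ref{sec:pfA}, it descends further to a dense open subset of $\PP(J)$.

The descended form is generically surjective, and by Lemma \ref{lem:ker} it is generically injective. Hence $V$ has rank $2\dim\PP(J)=2n$. By Proposition \ref{prop:main} and Lemma \ref{lem:desc}, the form is regular and is complete along every prime divisor of $\PP(J)$. Propositions \ref{prop:crit} and \ref{prop:irr} give $X$ and its properties. The bound on $b_{2}(X)$ is proved as in section \ref{sec:pfA}.\qed

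\subsection{The proof of Corollary \ref{cor:ex}}

(1) We give weight $\tau$ to $t$ and take $G=\Gm$ and $\theta=\chi$. Then $Z$ is a weighted projective stack, and $S$ is a smooth hypersurface of dimension $2r$ in $Z_{0}$, so $H^{2r-1}(S,\Q)=0$. By \cite{St2} we have $T=H^{2r}_{prim}(S,\Q)(r-1)$ and $h^{2,0}(T)=\dim\Jac(f_{0})_{0}=1$.

The partial derivatives of $f_{0}$ form a regular sequence. So a vector field which kills $f_{0}$ is a combination of the fields $(\partial_{i}f_{0})\partial_{j}-(\partial_{j}f_{0})\partial_{i}$, whose degrees $d-w_{i}-w_{j}$ are nonnegative. On the other hand, the coefficient of $t^{k}$ in an element of $\mathfrak{u}$ has degree $-k\tau<0$. Hence the pair is nondegenerate, and Theorem \ref{thm:B} applies. The bases in the table are computed from the Hilbert series $\prod(1-q^{d-w_{i}})/(1-q^{w_{i}})$ of $\Jac(f_{0})$.

(2) Let $\alpha$ and $\beta$ be very general forms of degrees 8 and 12 in $z=(z_{0},z_{1})$, and let
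$$f_{0}=y^{2}+x^{3}+\alpha(z)xw^{4}+\beta(z)w^{6}.$$
We let $G=\Gm^{2}$ act on $z_{i},w,x,y,t$ with bidegrees $(1,0)$, $(0,1)$, $(4,2)$, $(6,3)$, $(-m,1)$. Adding a large multiple of the second degree to the first gives a positive grading. Both $f_{0}$ and the volume form have bidegree $(12,6)$, so $r=1$, and $\dim G=2=N-2r-1$.

For $\theta=(3,1)$ the stable locus is given by $z\neq 0$ and $(w,x,y,t)\neq 0$, and $S$ is a very general elliptic K3 surface with a section. The residue $T\to H^{2}(S,\Q)$ sends $[\Omega'_{0}]$ to a nonzero holomorphic $2$-form. So the pair is of K3 type, and $T_{tr}$ is the transcendental part of $H^{2}(S,\Q)$, which has dimension 20.

The coefficient of $t^{k}$ in an element of $\mathfrak{u}$ has negative second degree, so it does not involve the $\partial/\partial z_{i}$. If it kills $f_{0}$, we fix a general $z$ and argue as in (1) in the variables $w,x,y$, and we find that it is zero. Hence the pair is nondegenerate.

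The $j$-th summand of $J$ is the part of $\Jac(f_{0})$ of bidegree $(12+jm,6-j)$. In these bidegrees only the derivatives with respect to $y$, $x$ and $w$ give relations. The first two eliminate $y$ and $x^{2}$, and we are left with
$$w^{6-j}\,\C[z]_{12+jm}\oplus xw^{4-j}\,\C[z]_{8+jm},$$
where the second term occurs only for $j\leq 4$. The derivative with respect to $w$ has bidegree $(12,5)$, and gives $m+1$ further relations when $j=1$. For $j=1,\dots,6$ the dimensions are therefore
$$m+21,\quad 4m+22,\quad 6m+22,\quad 8m+22,\quad 5m+13,\quad 6m+13.$$
So $n=30m+112$, and Theorem \ref{thm:B} gives $X$.

The base of a Lagrangian fibration of a projective irreducible symplectic manifold is a projective space (\cite{OA}, see also \cite{Liu}), so $X$ is singular. If $M_{v}$ is singular of dimension $2n$, then $v$ is not primitive and $n-1=v^{2}/2$ is not squarefree \cite{PR}. Here $n-1=3(10m+37)$, which is squarefree whenever $10m+37$ is prime. Finally, $b_{2}(K_{v})=7$ when $\dim K_{v}\geq 4$ by \cite{PR2}, while $b_{2}(X)\geq 22$.\qed

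\begin{oss}
The threefolds in (2) are fibered in del Pezzo surfaces of degree one. Their intermediate Jacobians appear in the description of $E_{8}$-bundles on $S$ in \cite{FMW} and \cite{CD}, and $60m+224$ is the expected dimension of the moduli space of such bundles with instanton number $m+12$.
\end{oss}

\begin{oss}\label{oss:mv}
Let $q(x_{0},\dots,x_{3})$ define a smooth quartic $S$, and let $f_{0}=uq$. Let $\Gm^{2}$ act on $x_{i},u,t$ with bidegrees $(1,0)$, $(-4,1)$, $(-e,1)$, where $e\geq 1$. This pair is nondegenerate, with $r=1$ and $\theta=\chi$. Here $f_{a}=uq+ts$ with $s$ of degree $e$, and $f_{a}=0$ is the blow-up of $\PP^{3}$ along the curve $q=s=0$. We get $\PP(J)=|\OO_{S}(e)|$, and the general fibers of $X$ are isogenous to the Jacobians of the curves in this linear system. Up to isogeny, this is the support fibration of $M_{v}$ for $v=e(0,h,0)$, where $h$ is the hyperplane class, as used in \cite{PR}.
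\end{oss}

\end{document}
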